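\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\EEE}{\mathfrak{E}}
\newcommand{\NNN}{\mathfrak{N}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\Ks}{\mathsf{K}}
\newcommand{\up}{\mathord{\uparrow}}

\begin{document}

\title{Primitive spectra and $K$-theory cosheaves of nuclear C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every second countable, locally compact, sober space $X$ is the
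primitive spectrum of a separable nuclear C*-algebra. Moreover, the K-theory of the
ideals of this algebra can be any cosheaf $F$ of $KU$-modules on $X$ with countable
homotopy groups. The pairs $(X,F)$ give a complete list of the separable nuclear stable
$\OOO_\infty$-absorbing C*-algebras whose ideals satisfy the UCT. It is also shown,
without the UCT, that every separable nuclear C*-algebra over $X$ is
$E_X$-equivalent to a unique separable nuclear stable $\OOO_\infty$-absorbing
C*-algebra with primitive spectrum $X$.
\end{abstract}

\maketitle

\section{Introduction}

The ideals $A(U)$ of a C*-algebra $A$ are indexed by the open subsets $U$ of its
primitive spectrum $X$. Kirchberg's classification theorem \cite{Kir}, \cite{Gabe:mem}
states that two separable nuclear stable $\OOO_\infty$-absorbing C*-algebras with
spectrum $X$ are isomorphic over $X$ precisely when they are $KK_X$-equivalent. If $X$ is
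a point and the Universal Coefficient Theorem (UCT, \cite{RS}) holds, this leads to a
list: there is exactly one algebra for each pair of countable abelian groups \cite{Ror}.
To obtain a list in general one has to know which spaces occur, which K-theoretic data
detect $KK_X$-equivalence, and which values these data take.

Dadarlat \cite{Dad} studied the second question for continuous fields. He proved that
over a finite dimensional compact metrizable space a $KK_X$-class is invertible as soon
as it is invertible on each fiber. He also found fields over the Hilbert cube with fiber
$\OOO_2$ and nonzero K-theory. Dadarlat and Meyer \cite{DM} then showed that
invertibility in ideal-related $E$-theory can always be tested on open sets. These
criteria apply to a class which is already given. We answer the three questions above,
with no separation or dimension hypothesis on $X$.

Following Kirchberg, we call $X$ a \emph{Dini space} if it is second countable, every
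point has a basis of compact neighborhoods, and $X$ is sober, that is, every irreducible
closed set is the closure of a unique point. Compact sets are not assumed to be
Hausdorff. The primitive spectrum of a separable C*-algebra is a Dini space
\cite[Ch.~3]{Dix}.

The groups $K_*(A)$ are the homotopy groups of a module $\Ks(A)$ over the complex
K-theory spectrum $KU$. A \emph{cosheaf} on $X$ is a functor $F$ from the open subsets of
$X$ to the $\infty$-category $\Mod(KU)$ such that $F(\emptyset)=0$, directed unions are
sent to colimits, and $F(U\cup V)$ is the pushout of
$F(U)\leftarrow F(U\cap V)\to F(V)$. It is \emph{countable} if all the groups $\pi_*F(U)$
are countable. A separable C*-algebra $A$ defines a countable cosheaf
$\Ks_A(U)=\Ks(A(U))$ on $\Prim(A)$.

Let $\PPP$ be the class of separable nuclear C*-algebras $A$ such that
$A\cong A\ot\OOO_\infty\ot\KKK$ and every ideal of $A$ satisfies the UCT.

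\begin{theorem}\label{main}
The assignment $A\mapsto(\Prim(A),\Ks_A)$ is a bijection from the isomorphism classes in
$\PPP$ to the equivalence classes of pairs $(X,F)$, where $X$ is a Dini space and $F$ is a
countable cosheaf on $X$. More precisely:
\begin{itemize}
\item[(i)] For every such pair there are $A\in\PPP$ and a homeomorphism
$\Prim(A)\cong X$ under which $\Ks_A\simeq F$.
\item[(ii)] Let $A,B\in\PPP$ have their spectra identified with $X$. Then every
equivalence $\Ks_A\simeq\Ks_B$ is induced, up to homotopy, by an isomorphism $A\to B$
which maps each $A(U)$ onto $B(U)$.
\end{itemize}
\end{theorem}

The unital version is Corollary~\ref{unital}. One cannot replace spectra by groups here:
over certain spaces with four points the K-groups of all subquotients, with all natural
maps between them, are not a complete invariant \cite{MN:filtrated}. For classifications
by groups over special spaces see \cite{DP}, \cite{DE} and \cite{MN:filtrated}.

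Most of the work goes into part (i). Already the case $F=0$ determines all primitive
spectra of separable C*-algebras.

\begin{theorem}\label{spectra}
For a topological space $X$ the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is the primitive spectrum of a separable C*-algebra;
\item[(ii)] $X$ is the primitive spectrum of a separable nuclear C*-algebra;
\item[(iii)] $X$ is a Dini space.
\end{itemize}
\end{theorem}

By the duality of \cite{HL}, this says that the ideal lattices of separable C*-algebras
are exactly the countably based distributive continuous lattices. Bratteli and Elliott
\cite{BE} realized the Dini spaces with a basis of compact open sets by AF algebras.
Harnisch and Kirchberg \cite{HK}, building on \cite{KR}, proved that a Dini space
satisfies (ii) if and only if it receives a pseudo-open and pseudo-epimorphic map from a
locally compact Polish space. They left open whether such a map always exists. We
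construct one in Section~\ref{sec:cover}.

The next result does not involve the UCT. A C*-algebra \emph{over} $X$ is a C*-algebra
$A$ with a continuous map $\Prim(A)\to X$. It is \emph{tight} if this map is a
homeomorphism. We write $E_X$ for the ideal-related $E$-theory of \cite{DM}.

\begin{theorem}\label{tight}
Every separable nuclear C*-algebra $A$ over a Dini space $X$ is $E_X$-equivalent to a tight
separable nuclear C*-algebra $A^\sharp$ with
$A^\sharp\cong A^\sharp\ot\OOO_\infty\ot\KKK$. The algebra $A^\sharp$ is unique up to
isomorphism over $X$.
\end{theorem}

Such models were constructed for continuous fields over compact metrizable spaces in
\cite[\S2]{Dad} and for finite spaces in \cite{MN:bootstrap}. Theorem~\ref{tight} makes no
continuity assumption on $A$. This allows us to realize a cosheaf first by an arbitrary
nuclear algebra over $X$, and to correct the spectrum afterwards.

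\begin{theorem}\label{equivalence}
Let $X$ be a Dini space.
\begin{itemize}
\item[(i)] Let $A$ and $B$ be separable C*-algebras over $X$. If $A$ is nuclear and each
$A(U)$ satisfies the UCT, then $E_X(A,B)$ is naturally isomorphic to the group
$[\Ks_A,\Ks_B]$ of homotopy classes of maps of cosheaves.
\item[(ii)] Every countable cosheaf on $X$ is equivalent to $\Ks_A$ for some $A$ as in
\textup{(i)}.
\end{itemize}
\end{theorem}

The closest earlier result is due to Bunke \cite{Bunke}, who identified ideal-related
$E$-theory with a category of sheaves over locally compact Hausdorff spaces, and with a
category of cosheaves over finite spaces and unions of finite open subspaces. The new step
for a general $X$ is Proposition~\ref{cubes}. It shows that every class in a cosheaf is
carried by a continuous map from a closed subset of the Hilbert cube to $X$.

The uniqueness assertions above rest on the theorems of Kirchberg and Gabe recalled in
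Theorem~\ref{KG}. We do not address the question of whether the UCT is automatic for
nuclear C*-algebras.

\section{Commutative covers of Dini spaces}\label{sec:cover}

All C*-algebras over a space are assumed to be separable. We fix a Dini space $X$ and a
countable basis $L$ which contains $\emptyset$ and $X$ and is closed under finite unions
and intersections.

We write $x\leq y$ if every open set containing $x$ contains $y$. For $S\subset X$ we
let $\up S$ be the set of all $y$ with $x\leq y$ for some $x\in S$. For open sets,
$V\ll U$ means that $V\subset C\subset U$ for some compact set $C$. By local compactness,
$V\ll U$ implies $V\ll W\ll U$ for some open $W$. A filter of open sets is
\emph{completely prime} if it contains a member of every family of open sets whose union
it contains. Since $X$ is sober, such a filter consists of the open neighborhoods of a
unique point.

Let $A$ be an algebra over $X$ with structure map $\psi:\Prim(A)\to X$, and let $A(U)$ be
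the ideal corresponding to $\psi^{-1}(U)$. For $a\in A$ set
\[
N_a(x)=\sup\{\|a+\mathfrak p\|:\mathfrak p\in\Prim(A),\ \psi(\mathfrak p)\leq x\}.
\]
Empty suprema are zero. Then $a\in A(U)$ if and only if $N_a$ vanishes outside $U$. We
say that $A$ is \emph{continuous} if every $N_a$ is lower semicontinuous. For Hausdorff
$X$ this is the usual notion of a continuous field. Continuity passes to ideals,
suspensions and direct sums. If $A$ is continuous and $J$ is an ideal, then
\[
s(J)=\bigcup_{a\in J}\{N_a>0\}
\]
is the smallest open set $U$ with $J\subset A(U)$. In particular $s$ preserves all suprema.

We use the Dini functions of \cite{Kir:Dini} in the following form. A lower
semicontinuous function $f:X\to[0,1]$ is a \emph{Dini function} if $\{f>t\}\ll\{f>t'\}$
whenever $t>t'\geq0$. We put $S(f)=\{f>0\}$.

\begin{lemma}\label{bump}
If $V\ll U$, there is a Dini function $g$ with $g=1$ on $V$ and $S(g)\subset U$.
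\end{lemma}

\begin{proof}
By interpolation choose open sets $V_r$, for dyadic $r\in[0,1]$, with $V_0=U$, $V_1=V$ and
$V_r\ll V_{r'}$ for $r>r'$. Set $g(x)=\sup\{r:x\in V_r\}$. Then
$\{g>t\}=\bigcup_{r>t}V_r$ for $t\geq 0$, and the assertions follow.
\end{proof}

\begin{lemma}\label{subdivide}
Let $f$ be a Dini function, $\WWW$ an open cover of $S(f)$, and $\ep>0$. There is a
finite, possibly empty, family of nonzero Dini functions $f_i$ such that
\begin{itemize}
\item[(a)] $S(f_i)\subset\{f>\|f_i\|\}$, so that $f_i\leq f$ and $S(f_i)\ll S(f)$;
\item[(b)] $\max_if_i\geq f-\ep$;
\item[(c)] each $S(f_i)$ lies in a member of $\WWW$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta=\ep/2$. For each integer $j\geq1$ with $j\delta<1$ choose a compact set $C_j$
with $\{f>(j+1)\delta\}\subset C_j\subset\{f>j\delta\}$. For $x\in C_j$ pick $W\in\WWW$
containing $x$. By Lemma~\ref{bump} there is a Dini function $g$ which equals $1$ on a
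neighborhood of $x$ and satisfies $S(g)\subset W\cap\{f>j\delta\}$. Finitely many of these
neighborhoods cover $C_j$. Let the $f_i$ be the corresponding functions $j\delta g$, for
all $j$. Then (a) and (c) hold.

If $f(x)>\ep$, there is $j\geq1$ with $(j+1)\delta<f(x)\leq(j+2)\delta$. Then $x\in C_j$,
and so $f_i(x)=j\delta\geq f(x)-\ep$ for some $i$.
\end{proof}

Repeated subdivision gives a map from a totally disconnected space to $X$. This map is far
from being open. We correct this by placing over each point an interval whose length is
the limit of the heights $\|f_i\|$. The construction resembles that of a Milyutin map, with
maxima in place of averages.

\begin{theorem}\label{cover}
There are a second countable locally compact Hausdorff space $P$ and a continuous map
$\pi:P\to X$ with the following properties.
\begin{itemize}
\item[(i)] The set $\up\pi(G)$ is open for every open $G\subset P$.
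\item[(ii)] If $U$ is open and $x\in U$, there is $p\in P$ with $\pi(p)\in U$ and
$\pi(p)\leq x$.
\item[(iii)] The algebra $C_0(P)$ is contractible over $X$.
\end{itemize}
Consequently $C_0(P)$ is continuous over $X$, and $\pi^{-1}(U)\subset\pi^{-1}(V)$ implies
$U\subset V$ for open sets $U$ and $V$.
\end{theorem}

\begin{proof}
Let $(\WWW_k)_{k\geq0}$ list the finite subsets of $L$, each one infinitely often. We build
a countable forest of finitely branching rooted trees. Each node $\nu$ carries a nonzero
Dini function $f_\nu$, and we write $S_\nu=S(f_\nu)$. There is one root for each pair
$\emptyset\neq V\ll W$ in $L$, carrying a function given by Lemma~\ref{bump}. Roots have
depth $0$. The children of a node $\nu$ of depth $k$ are obtained by applying
Lemma~\ref{subdivide} to $f_\nu$ with $\ep=2^{-k-2}$. We use the cover $\WWW_k$ if it covers
$S_\nu$, and the cover $\{X\}$ otherwise.

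Let $\Omega$ be the space of infinite branches $\omega=(\nu_0,\nu_1,\dots)$. The sets
$[\nu]$ of branches passing through $\nu$ are compact and open, and form a basis. The
function $h(\omega)=\inf_k\|f_{\nu_k}\|$ is upper semicontinuous.

The open sets which contain some $S_{\nu_k}$ form a proper filter, and we claim that it is
completely prime. Suppose that $S_{\nu_k}\subset\bigcup_\alpha U_\alpha$. Since
$S_{\nu_{k+1}}\ll S_{\nu_k}$, the set $S_{\nu_{k+1}}$ is covered by finitely many members of
$L$, each contained in some $U_\alpha$. This finite family is $\WWW_m$ for some $m>k$. By
(c), $S_{\nu_{m+1}}$ lies in some $U_\alpha$, which proves the claim.

Let $x(\omega)\in X$ be the point determined by this filter. It lies in every $S_{\nu_k}$,
and these sets form a basis of its neighborhoods. Therefore $\omega\mapsto x(\omega)$ is
continuous, and
\begin{equation}\label{order}
x(\omega)\leq y\quad\Longleftrightarrow\quad y\in S_{\nu_k}\ \text{for all }k.
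\end{equation}
Define
\[
P=\{(\omega,t):0<t\leq h(\omega)\},\qquad\pi(\omega,t)=x(\omega).
\]
The set $P$ is closed in $\Omega\times(0,1]$, hence locally compact.

Fix a node $\nu$. For $k$ at least the depth of $\nu$, let $m_k$ be the maximum of the
functions $f_\mu$ over the descendants $\mu$ of $\nu$ of depth $k$. By (a) and (b),
\[
m_k-2^{-k-2}\leq m_{k+1}\leq m_k.
\]
Thus $(m_k)$ decreases uniformly to a function $F_\nu\geq f_\nu-1/2$. Being a uniform limit
of lower semicontinuous functions, $F_\nu$ is lower semicontinuous. We claim that for
$t\geq0$
\begin{equation}\label{level}
\{F_\nu>t\}=\up\{x(\omega):\omega\in[\nu],\ h(\omega)>t\}.
\end{equation}
Suppose that $c=F_\nu(y)>t$. The descendants $\mu$ of $\nu$ with $f_\mu(y)\geq c$ form an
infinite subtree. By K\"onig's lemma it contains an infinite branch $\omega$. Then
$h(\omega)\geq c$, and $x(\omega)\leq y$ by \eqref{order}. Conversely, let
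$\omega\in[\nu]$ and $x(\omega)\leq y$. Then $y\in S_{\nu_{k+1}}$ for all $k$, so (a) gives
$f_{\nu_k}(y)>\|f_{\nu_{k+1}}\|\geq h(\omega)$. Hence $F_\nu(y)\geq h(\omega)$, and
\eqref{level} is proved.

The sets $G=P\cap([\nu]\times(t,t'))$ with $0\leq t<t'$ form a basis of $P$. The projection
of $G$ to $\Omega$ is $\{\omega\in[\nu]:h(\omega)>t\}$. So $\up\pi(G)=\{F_\nu>t\}$ is open,
and (i) follows.

For (ii) choose $V\ll W$ in $L$ with $x\in V$ and $W\subset U$, and let $\nu$ be the
corresponding root. Then $F_\nu(x)\geq1/2$. By \eqref{level} there is $\omega\in[\nu]$ with
$h(\omega)>0$ and $x(\omega)\leq x$. Moreover $x(\omega)\in S_\nu\subset U$.

For (iii) extend $a\in C_0(P)$ by $a(\omega,0)=0$. The formula
$a_r(\omega,t)=a(\omega,rt)$, $r\in[0,1]$, defines a homotopy from zero to the identity
which preserves each ideal $C_0(\pi^{-1}(U))$.

Finally, $\{N_a>t\}=\up\pi(\{|a|>t\})$ is open by (i), so $C_0(P)$ is continuous. If
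$x\in U\setminus V$, the point $p$ given by (ii) satisfies $\pi(p)\in U\setminus V$.
\end{proof}

\section{Tight C*-algebras and $E_X$-equivalence}\label{sec:tight}

Let $Z$ be a second countable sober space. The objects of the category $\EEE(Z)$ of
\cite{DM} are the C*-algebras over $Z$. The group $E_Z(A,B)$ consists of the homotopy
classes of asymptotic morphisms $SA\ot\KKK\to SB\ot\KKK$ which map each $SA(U)\ot\KKK$
asymptotically into $SB(U)\ot\KKK$. It is enough to require this for $U$ in a basis. An
\emph{extension over $Z$} is a sequence $I\to B\to A$ such that
$0\to I(U)\to B(U)\to A(U)\to0$ is exact for every $U$.

\begin{theorem}[{\cite[\S\S2--3]{DM}}]\label{DM}
The category $\EEE(Z)$ has the following properties.
\begin{itemize}
\item[(a)] It is triangulated, $S^2A\cong A$, and countable direct sums are coproducts.
Extensions over $Z$ give exact triangles, and every exact triangle is isomorphic to a
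mapping cone triangle. The canonical functor to $\EEE(Z)$ is the universal half-exact,
stable, homotopy invariant functor.
\item[(b)] Every morphism from $A$ to $B$ has, after suspension and stabilization, the form
$[\rho]\circ[q]^{-1}$. Here $\rho$ is a $*$-homomorphism over $Z$, and $q$ is the quotient
map of an extension over $Z$ of $SA\ot\KKK$ by $C_0[0,\infty)\ot SB\ot\KKK$.
\item[(c)] A morphism is invertible if and only if its component in $E(A(U),B(U))$ is
invertible for every open set $U$.
\item[(d)] Let $Z_n$ be the finite $T_0$-quotient of $Z$ determined by the first $n$
members of a countable basis. Restriction gives an exact sequence
\[
0\to\textstyle\varprojlim^1E_{Z_n}(A,SB)\to E_Z(A,B)\to\varprojlim E_{Z_n}(A,B)\to0.
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Kirchberg \cite{Kir}, Gabe \cite{Gabe:lift}, \cite{Gabe:mem}]\label{KG}
Let $A$ and $B$ be tight nuclear stable $\OOO_\infty$-absorbing C*-algebras over $X$. Then
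the natural map $KK_X(A,B)\to E_X(A,B)$ is bijective, and every invertible element is the
class of an isomorphism over $X$.
\end{theorem}

We first replace an algebra over $X$ by a continuous one. The map $\pi:P\to X$ is the one
from Theorem~\ref{cover}.

\begin{propos}\label{resolution}
For every nuclear algebra $A$ over $X$ there is an extension $I\to B\to A$ over $X$ in which
$B$ is nuclear, continuous, and isomorphic to zero in $\EEE(X)$.
\end{propos}

\begin{proof}
We may assume that $A\neq0$. Let $D=C_0((0,1],A)$, with structure map
$\psi:\Prim(D)\to X$. Let $(\sigma_rd)(t)=d(rt)$, $r\in[0,1]$, be its contraction. Choose a
dense sequence $(d_i)$ in $D$ and write $L=\{W_1,W_2,\dots\}$.

Consider positive integers $k,i,l$ with $i\leq k$ and $l\leq k\|d_i\|$. The set
\[
C=\{\mathfrak p\in\Prim(D):\|d_i+\mathfrak p\|\geq l/k\}
\]
is compact. Fix $\mathfrak p\in C$. Let $V$ be the intersection of those sets among
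$W_1,\dots,W_k$ which contain $\psi(\mathfrak p)$, and let $V'$ be the union of the others.
Then $D(V')\subset\mathfrak p$. The quotient $D/D(V')$ is a cone, hence quasidiagonal
\cite{Voi}. So there is a completely positive contraction $\varphi:D\to M_n$ which vanishes
on $D(V')$, satisfies $\|\varphi(d_i)\|>(l-1)/k$, and is multiplicative within $1/k$ on the
compact set $\{\sigma_rd_j:j\leq k,\ r\in[0,1]\}$.

By Theorem~\ref{cover}(ii) there is $p\in\pi^{-1}(V)$ with $\pi(p)\leq\psi(\mathfrak p)$.
Choose a positive contraction $e\in C_0(\pi^{-1}(V))$ which equals $1$ on an open
neighborhood $G$ of $p$. Define a completely positive contraction
\[
\Phi:D\to C_0(P,M_n),\qquad\Phi(d)(q)=\varphi(\sigma_{e(q)}d).
\]
It is multiplicative within $1/k$ on $d_1,\dots,d_k$. For $j\leq k$ it maps $D(W_j)$ into
$C_0(\pi^{-1}(W_j),M_n)$, because either $V\subset W_j$ or $W_j\subset V'$. Furthermore,
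$N_{\Phi(d_i)}>(l-1)/k$ on $\up\pi(G)$, which is an open neighborhood of
$\psi(\mathfrak p)$.

Finitely many of these neighborhoods cover $\psi(C)$, and hence cover $\up\psi(C)$. We
retain the corresponding maps. For each $k$ only finitely many maps are retained. List
them all, in order of increasing $k$, as $\Phi_m:D\to B_m=C_0(P,M_{n_m})$. This sequence
is asymptotically multiplicative. Since $D(U)$ is the closed sum of the ideals $D(W_j)$
with $W_j\subset U$, we have
\begin{equation}\label{asy}
\mathrm{dist}(\Phi_m(d),B_m(U))\to0\qquad\text{for }d\in D(U).
\end{equation}
We also have
\begin{equation}\label{dominate}
\limsup_mN_{\Phi_m(d)}(x)\geq N_d(x)\qquad\text{for }d\in D,\ x\in X.
\end{equation}
To see this we may assume that $d=d_i$ and $N_d(x)>0$. For large $k$ let $l$ be the largest
integer with $l/k<N_d(x)$. Then $x\in\up\psi(C)$ for the corresponding set $C$. So some
map $\Phi$ retained at stage $k$ satisfies $N_{\Phi(d)}(x)>N_d(x)-2/k$.

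Now set
\[
B=\Big\{(d,(b_m))\in D\oplus\prod_mB_m:\|b_m-\Phi_m(d)\|\to0\Big\}.
\]
This is an extension of $D$ by $\bigoplus_mB_m$, so it is separable and nuclear. As a set,
$\Prim(B)$ is the disjoint union of $\Prim(D)$ and copies of $P$. Define
$\psi_B:\Prim(B)\to X$ by $\psi$ and $\pi$ on these pieces. The intersection of the
primitive ideals outside $\psi_B^{-1}(U)$ is
\[
B(U)=\{(d,(b_m))\in B:d\in D(U),\ b_m\in B_m(U)\text{ for all }m\}.
\]
By \eqref{asy} this ideal is an extension of $D(U)$ by $\bigoplus_mB_m(U)$. So it is
contained in no member of $\psi_B^{-1}(U)$. It follows that $\psi_B^{-1}(U)$ is open, and
that $B$ is an extension over $X$ of two algebras which are contractible over $X$. Thus
$B\cong0$ in $\EEE(X)$.

For $b=(d,(b_m))\in B$, inequality \eqref{dominate} gives
\[
N_b=\max\{N_d,\ \textstyle\sup_mN_{b_m}\}=\sup_mN_{b_m}.
\]
This function is lower semicontinuous, so $B$ is continuous. The composite $B\to D\to A$,
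where the second map is evaluation at $1$, maps each $B(U)$ onto $A(U)$. Let $I$ be its
kernel.
\end{proof}

The next lemma is derived in the reference from the abelian subalgebras of \cite{KR} and
Michael's selection theorem.

\begin{lemma}[{\cite[\S5]{Gabe:O2}}]\label{cp}
Let $A$ be a separable nuclear C*-algebra, and let $\Theta$ be a self-map of its ideal
lattice which preserves all suprema, including $0$. Then there is a completely positive map
$\theta:A\to A$ such that $\theta(J)$ generates the ideal $\Theta(J)$ for every ideal $J$.
\end{lemma}

The following use of a Toeplitz--Pimsner algebra is due to Harnisch and Kirchberg
\cite{HK}; for $X$ a point see also \cite{Kum}. We give the argument in the form that we
need.

\begin{propos}\label{toeplitz}
Let $A$ be a continuous nuclear algebra over $X$ such that $A(U)\subset A(V)$ implies
$U\subset V$. Then there are a tight nuclear algebra $\TTT$ and an inclusion
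$A\subset\TTT$ which is an $E_X$-equivalence.
\end{propos}

\begin{proof}
Apply Lemma~\ref{cp} to $\Theta(J)=A(s(J))$. Let $\HHH_0=A\ot_\theta A$ be the
correspondence over $A$ with inner product
$\langle a\ot b,a'\ot b'\rangle=b^*\theta(a^*a')b'$. Let $\HHH$ be the direct sum of
countably infinitely many copies of $\HHH_0$. For every ideal $J$ of $A$,
\begin{equation}\label{inner}
\overline{\mathrm{span}}\,\langle\HHH,J\HHH\rangle=A(s(J))\supset J.
\end{equation}
Let $\TTT$ be the Toeplitz algebra of $\HHH$. It is separable, and it is nuclear by
\cite[Thm.~7.2]{Kat}. Let $\TTT(U)$ be the ideal generated by $A(U)$.

By \eqref{inner} we have $A(U)\HHH\subset\HHH A(U)$. So $\HHH_U=\HHH/\HHH A(U)$ is a full
correspondence over $A/A(U)$. Its left action is faithful: if an ideal $J$ acts trivially,
then \eqref{inner} gives $J\subset A(U)$. By the universal properties, $\TTT/\TTT(U)$ is the
Toeplitz algebra of $\HHH_U$. In particular $\TTT(U)\cap A=A(U)$.

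Let $I$ be any ideal of $\TTT$ and put $J=I\cap A$. Then $\langle\HHH,J\HHH\rangle\subset J$,
so $J=A(U)$ with $U=s(J)$ by \eqref{inner}. A faithful representation of $\TTT/I$ gives a
representation of $\TTT/\TTT(U)$ which is faithful on $A/A(U)$. By \cite[Thm.~3.1]{FR}, a
representation of the Toeplitz algebra of a direct sum of correspondences is faithful if,
for each finite set of summands, the coefficient algebra acts faithfully on the orthogonal
complement of the ranges of their creation operators. In our case this complement contains
the range of a further copy of $\HHH_0/\HHH_0A(U)$, on which $A/A(U)$ acts faithfully. Hence
$I=\TTT(U)$.

Thus $U\mapsto\TTT(U)$ is an order isomorphism onto the ideal lattice of $\TTT$. Since $X$
and $\Prim(\TTT)$ are sober, it comes from a homeomorphism. So $\TTT$ is tight over $X$.

The inclusions $A\subset\TTT$ and $A/A(U)\subset\TTT/\TTT(U)$ are $KK$-equivalences by
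\cite[Thm.~4.4]{Pim}. By exactness, $A(U)\subset\TTT(U)$ is an $E$-equivalence for every
$U$. We conclude by Theorem~\ref{DM}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectra}]
Only (iii)$\Rightarrow$(ii) remains to be shown. Apply Proposition~\ref{toeplitz} to the
algebra $C_0(P)$ of Theorem~\ref{cover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tight}]
Let $I\to B\to A$ be given by Proposition~\ref{resolution}. Then $I$ is continuous and
nuclear, and $I\cong SA$ in $\EEE(X)$. By Theorem~\ref{cover}, the algebra
$SI\oplus C_0(P)$ is $E_X$-equivalent to $A$ and satisfies the hypotheses of
Proposition~\ref{toeplitz}. Let $\TTT$ be the resulting tight algebra and put
$A^\sharp=\TTT\ot\OOO_\infty\ot\KKK$. This algebra is tight, and it is $E_X$-equivalent to
$\TTT$ by Theorem~\ref{DM}(c). Uniqueness follows from Theorem~\ref{KG}.
\end{proof}

\section{Cosheaves and the Hilbert cube}\label{sec:cubes}

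We use the standard properties of the functor $\Ks$ from separable C*-algebras to
$\Mod(KU)$; see \cite{LN}, \cite{BEL}. It is stable and homotopy invariant, sends extensions
to cofiber sequences, preserves inductive limits, and satisfies $\Ks(\mathbb C)=KU$. We write
$\Map$ for mapping spectra and $[\,\cdot\,,\cdot\,]$ for $\pi_0\Map$.

By a \emph{diagram} we mean a functor $L\to\Mod(KU)$. A diagram $F$ is \emph{excisive} if
$F(\emptyset)=0$ and $F(U\cup V)$ is the pushout of $F(U)\leftarrow F(U\cap V)\to F(V)$ for
all $U,V\in L$. Every open set is the directed union of the members of $L$ which it
contains. So a cosheaf is the left Kan extension of its restriction to $L$, and restriction
is fully faithful. We therefore regard cosheaves as excisive diagrams. For a module $M$ and
$W\in L$, let $M[W]$ be the diagram with value $M$ at every $V\supset W$ and value $0$
elsewhere. Then
\begin{equation}\label{yoneda}
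\Map(M[W],F)\simeq\Map(M,F(W)).
\end{equation}

An \emph{$L$-algebra} is a separable C*-algebra $A$ with a lattice homomorphism
$W\mapsto A(W)$ from $L$ to its ideals such that $A(\emptyset)=0$ and $A(X)=A$. Its diagram
$\Ks_A$ is excisive. Every algebra over $X$ is an $L$-algebra.

A \emph{labelling} of a cube $Y=[0,1]^n$ is a map $\ell:Y\to L$ which is constant on each
open face, and such that each $y$ has a neighborhood on which $\ell\subset\ell(y)$. Then the
sets $Y_V=\{y:\ell(y)\subset V\}$ are open, and we obtain a diagram
\[
R(\ell)(V)=\Ks(C_0(Y_V)).
\]
We modify labellings in two ways.

\emph{Splitting.} Given $U_0,U_1\in L$, put $U_t=U_0\cap U_1$ for $0<t<1$. Label
$Y\times[0,1]$ by
\[
\ell'(y,t)=\begin{cases}\ell(y)\cap U_t&\text{if }\ell(y)\subset U_0\cup U_1,\\
\ell(y)&\text{otherwise.}\end{cases}
\]

\emph{Shrinking.} Given $U'\subset U$ in $L$, label $Y$ by $\ell'(y)=\ell(y)\cap U'$ if
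$\ell(y)\subset U$, and by $\ell'(y)=\ell(y)$ otherwise.

In both cases $\ell'$ is a labelling. Since labels only decrease, pulling back functions
gives a map $R(\ell)\to R(\ell')$.

\begin{lemma}\label{moves}
Let $\ell$ be a labelling.
\begin{itemize}
\item[(i)] If $\ell'$ is a splitting of $\ell$ and $F$ is excisive, then
$\Map(R(\ell'),F)\to\Map(R(\ell),F)$ is an equivalence.
\item[(ii)] Let $F$ be a cosheaf and $U\in L$. Every map $R(\ell)\to F$ extends, up to
homotopy, over the shrinking defined by some $U'\ll U$ in $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Order the finitely many values of $\ell$ linearly, compatibly with inclusion. The preimages
of the initial segments filter $Y$ by open sets. This filters both $R(\ell)$ and $R(\ell')$,
and the map between them respects the filtrations. For a value $W$ put $Z=\ell^{-1}(W)$. The
corresponding subquotient of $R(\ell)$ is $\Ks(C_0(Z))[W]$.

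(i) If $W\not\subset U_0\cup U_1$, the map of subquotients is an equivalence by homotopy
invariance. Otherwise put $W_t=W\cap U_t$, so that $W=W_0\cup W_1$ and
$W_{1/2}=W_0\cap W_1$. The subquotient of $R(\ell')$ is
\[
V\mapsto\Ks\big(C_0(Z\times\{t:W_t\subset V\})\big).
\]
The set $\{t:W_t\subset V\}$ is $[0,1]$ if $V\supset W$. It is a half-open interval if $V$
contains exactly one of $W_0,W_1$. It is $(0,1)$ if $V$ contains $W_{1/2}$ but neither $W_0$
nor $W_1$, and it is empty in the remaining case.

Let $G$ be the cofiber of the map of subquotients, and let $M=\Ks(C_0(Z\times(0,1)))$. In the
third case the natural map $M[W_{1/2}]\to G$ is an equivalence at $V$. In the other three
cases $G(V)=0$. Let $H$ be the pushout of $M[W_0]\leftarrow M[W]\to M[W_1]$. Then
$\Map(H,G)=0$ by \eqref{yoneda}, and by comparing values we see that
$H\to M[W_{1/2}]\to G$ is a cofiber sequence. Hence $\Map(G,F)$ is the fiber of
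\[
\Map(M,F(W_0\cap W_1))\to\Map\big(M,F(W_0)\times_{F(W)}F(W_1)\big).
\]
This fiber vanishes, since $F$ is excisive and pushout squares of modules are pullback
squares. Assertion (i) follows by induction along the filtration.

(ii) Write $U$ as an increasing union of sets $U_i\ll U$ in $L$. Let $\ell_i$ be the
shrinking defined by $U_i\subset U$. It suffices to show that
\[
\mathrm{colim}_i\,\Map(R(\ell_i),F)\to\Map(R(\ell),F)
\]
is an equivalence, and this can be checked on subquotients. If $W\not\subset U$ there is
nothing to prove. If $W\subset U$, the map in question is
\[
\mathrm{colim}_i\,\Map\big(\Ks(C_0(Z)),F(W\cap U_i)\big)\to\Map\big(\Ks(C_0(Z)),F(W)\big).
\]
The locally closed set $Z$ is a finite union of open faces, so $\Ks(C_0(Z))$ is a compact
object of $\Mod(KU)$. Since $F(W)=\mathrm{colim}_iF(W\cap U_i)$, the map is an equivalence.
\end{proof}

\begin{propos}\label{cubes}
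Let $W\in L$.
\begin{itemize}
\item[(i)] There is a commutative unital $L$-algebra $G_W$, with $G_W(W)=G_W$, such that
evaluation at $[1]$ is a bijection $[\Ks_{G_W},F]\to\pi_0F(W)$ for every excisive diagram
$F$.
\item[(ii)] Let $F$ be a cosheaf and $\xi\in\pi_0F(W)$. There are a closed subset $Y$ of the
Hilbert cube, a continuous map $Y\to W\subset X$, and a map of cosheaves $\Ks_{C(Y)}\to F$
which sends $[1]$ to $\xi$.
\end{itemize}
The zero algebra and the empty set are allowed here.
\end{propos}

\begin{proof}
Let $\ell_0$ label a point by $W$, so that $R(\ell_0)=KU[W]$. Suppose that
$\ell_0,\ell_1,\dots$ is a sequence of splittings and shrinkings in which every pair
$(U_0,U_1)$ is used for splitting infinitely often. Regard the $\ell_n$ as a decreasing
sequence of functions on the Hilbert cube $Q$, and put
\[
Q_V=\{y\in Q:\ell_n(y)\subset V\text{ for some }n\},\qquad Y=Q\setminus Q_\emptyset.
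\]
The sets $Q_V$ are open and $Q_W=Q$. The map $V\mapsto Q_V$ preserves intersections of
pairs because the $\ell_n$ decrease. It preserves unions of pairs because of the splittings.
So the ideals $C_0(Y\cap Q_V)$ make $C(Y)$ an $L$-algebra.

By continuity of K-theory, $R_\infty=\mathrm{colim}_nR(\ell_n)$ is the diagram
$V\mapsto\Ks(C_0(Q_V))$. The fiber of the restriction map $R_\infty\to\Ks_{C(Y)}$ is
$\Ks(C_0(Q_\emptyset))[\emptyset]$. Therefore, for excisive $F$,
\begin{equation}\label{limit}
\Map(\Ks_{C(Y)},F)\simeq\Map(R_\infty,F)\simeq\lim_n\Map(R(\ell_n),F).
\end{equation}

For (i) use splittings only, and let $G_W=C(Y)$. By Lemma~\ref{moves}(i), the limit in
\eqref{limit} is $\Map(KU[W],F)=F(W)$.

For (ii) insert shrinking steps so that every $U\in L$ is treated infinitely often. Start
with the map $R(\ell_0)\to F$ given by $\xi$, and extend it step by step using
Lemma~\ref{moves}. At a shrinking step for $U$ we take the set $U'\ll U$ provided by that
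lemma. By \eqref{limit} we obtain a map $\Ks_{C(Y)}\to F$ sending $[1]$ to $\xi$.

It remains to see that the $L$-algebra $C(Y)$ is an algebra over $X$. For $y\in Y$, the open
sets containing some $\ell_n(y)$ form a proper filter. Suppose that $U=\ell_n(y)$ is covered
by open sets $U_\alpha$. A later shrinking step gives $\ell_m(y)\subset U'\ll U$. So
$\ell_m(y)\subset V_1\cup\dots\cup V_r$, where each $V_j$ is in $L$ and lies in some
$U_\alpha$. It follows that $y\in Q_{V_j}$ for some $j$. Thus the filter is completely
prime, and it defines a point $f(y)\in W$. Since $f^{-1}(V)=Y\cap Q_V$ for $V\in L$, the map
$f$ is continuous and induces the given ideals.
\end{proof}

\section{Classification and the range of the invariant}\label{sec:range}

The $L$-algebras are the C*-algebras over the second countable sober space $\hat X$ of prime
filters of $L$. We write $\EEE(L)$ and $E_L$ for $\EEE(\hat X)$ and $E_{\hat X}$, and
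similarly for sublattices of $L$. If $A$ and $B$ are algebras over $X$, then
\begin{equation}\label{same}
E_X(A,B)=E_L(A,B),
\end{equation}
because on both sides equivariance of cycles and of homotopies is tested on the basis $L$.

The functor $A\mapsto\Ks_A$, with values in the homotopy category of diagrams, extends
uniquely to $\EEE(L)$. To see this, compose it with the Yoneda embedding and apply the
universal property in Theorem~\ref{DM}(a). The extension preserves countable coproducts. It
is exact, since it sends mapping cone triangles to fiber sequences. By uniqueness it commutes
with restriction to sublattices and with evaluation at any $W\in L$.

A full triangulated subcategory is \emph{localizing} if it is closed under isomorphisms and
countable coproducts. Let $\NNN(L)\subset\EEE(L)$ consist of the objects isomorphic to nuclear
algebras $A$ such that every $A(W)$ satisfies the UCT. Define $\NNN(X)\subset\EEE(X)$ in the
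same way, using all open sets. By Theorem~\ref{DM}(b), a morphism between nuclear algebras is
isomorphic to a $*$-homomorphism between nuclear algebras, whose mapping cone is nuclear.
With the permanence properties of the UCT \cite{RS}, this shows that $\NNN(L)$ and $\NNN(X)$
are localizing.

We shall use the usual cellular approximation argument twice.

\begin{lemma}\label{cells}
Let $\mathfrak T$ be a triangulated category with countable coproducts, and let $\mathfrak C$
be a localizing subcategory. Let $H_*$ be a homology theory on $\mathfrak T$ which preserves
countable coproducts and takes countable values. Suppose that for each object $B$ the images
of the morphisms from objects of $\mathfrak C$ generate $H_*(B)$. Then every $B$ receives a
morphism from an object of $\mathfrak C$ which is bijective on $H_*$.
\end{lemma}

\begin{proof}
By taking coproducts we find, for each object, a morphism from $\mathfrak C$ which is
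surjective on $H_*$. Let $C_0\to B$ be such a morphism. Given $C_n\to B$, choose such a
morphism from some $C'\in\mathfrak C$ to its fiber, and let $C_{n+1}$ be the cofiber of
$C'\to C_n$. Then $C_n\to B$ extends to $C_{n+1}$, and the kernel of $H_*(C_n)\to H_*(B)$ is
mapped to zero in $H_*(C_{n+1})$. The homotopy colimit of the $C_n$ has the required
property.
\end{proof}

\begin{propos}\label{faithful}
For $A\in\NNN(L)$ and any $L$-algebra $B$, the map $E_L(A,B)\to[\Ks_A,\Ks_B]$ is bijective.
\end{propos}

\begin{proof}
We may assume that $A$ is nuclear and that each $A(W)$ satisfies the UCT. Let $L_n$ be the
finite sublattice generated by $\emptyset$, $X$ and the first $n$ members of $L$. We first
show that
\begin{equation}\label{finite}
E_{L_n}(A,B)\to[\Ks_A|_{L_n},\Ks_B|_{L_n}]
\end{equation}
is bijective for all $B$. A maximal chain in $L_n$ filters $A$ by ideals. Each subquotient is
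a nuclear UCT algebra $D$ placed at one point of the corresponding finite space. By the five
lemma it is enough to treat such a subquotient. Let $W\in L_n$ be the smallest open set
containing that point. The left side of \eqref{finite} is then $E(D,B(W))$, by the definition
of equivariance. The right side is $[\Ks(D),\Ks(B(W))]$, by \eqref{yoneda}. The map between
these groups is bijective for $D=\mathbb C$. Both are cohomology theories in $D$ which turn
countable sums into products, so it is bijective for all $D$ in the bootstrap class.

Let $H^n_0$ be the group in \eqref{finite}, and let $H^n_1$ be the same group with $SB$ in
place of $B$. A mapping spectrum of diagrams on $L$ is the limit of the mapping spectra on the
$L_n$. Together with Theorem~\ref{DM}(d), this gives two exact sequences
\begin{align}
0\to\textstyle\varprojlim^1H^n_1\to\ &E_L(A,B)\to\varprojlim H^n_0\to0,\label{M1}\\
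0\to\textstyle\varprojlim^1H^n_1\to\ &[\Ks_A,\Ks_B]\to\varprojlim H^n_0\to0.\label{M2}
\end{align}
Our map commutes with the two surjections. We shall not need to compare the two injections.

Suppose that $A=G_W$. Evaluation at $[1]$ is injective on $[\Ks_A,\Ks_B]$ by
Proposition~\ref{cubes}(i), and it factors through $\varprojlim H^n_0$. So \eqref{M2} shows
that $\varprojlim^1H^n_1=0$. Both surjections are then bijective. This proves the proposition
for $G_W$, and shows that $E_L(G_W,B)\cong K_0(B(W))$ by evaluation at $[1]$. The
proposition follows for all objects of the localizing subcategory
$\mathfrak C\subset\NNN(L)$ generated by the $G_W$.

Finally, let $A\in\NNN(L)$ be arbitrary. Apply Lemma~\ref{cells} in $\EEE(L)$ to $\mathfrak C$
and to $H_*(B)=\bigoplus_{W\in L}K_*(B(W))$. We obtain a morphism $A'\to A$ with
$A'\in\mathfrak C$ whose cone $A''\in\NNN(L)$ satisfies $\Ks_{A''}=0$. By \eqref{finite} and
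\eqref{M1} we have $E_L(A'',A'')=0$. Hence $A\cong A'$ belongs to $\mathfrak C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equivalence}]
Part (i) follows from Proposition~\ref{faithful} and \eqref{same}.

For (ii), let $\mathfrak T$ be the homotopy category of countable cosheaves. It is
triangulated and has countable coproducts, computed objectwise. The functor
$\NNN(X)\to\mathfrak T$ is exact, preserves countable coproducts, and is fully faithful by
(i). So its essential image $\mathfrak C$ is localizing. It contains all shifts of the
cosheaves $\Ks_{C(Y)}$ of Proposition~\ref{cubes}(ii). That proposition therefore verifies
the hypothesis of Lemma~\ref{cells} for $H_*(F)=\bigoplus_{W\in L}\pi_*F(W)$. A map of
cosheaves which is bijective on $H_*$ is an equivalence. Hence $\mathfrak C=\mathfrak T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) By Theorem~\ref{equivalence}(ii) there is a nuclear algebra $A$ over $X$ such that
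$\Ks_A\simeq F$ and each $A(U)$ satisfies the UCT. Let $A^\sharp$ be given by
Theorem~\ref{tight}. Then $\Prim(A^\sharp)\cong X$ and $\Ks_{A^\sharp}\simeq\Ks_A\simeq F$.
Every ideal of $A^\sharp$ has the form $A^\sharp(U)$. It is $E$-equivalent to $A(U)$, hence
$KK$-equivalent to it by nuclearity, and so it satisfies the UCT. Thus $A^\sharp\in\PPP$.

(ii) By Theorem~\ref{equivalence}(i), the given equivalence and its inverse come from mutually
inverse elements of $E_X(A,B)$ and $E_X(B,A)$. Now apply Theorem~\ref{KG}.
\end{proof}

\begin{corollary}\label{unital}
The assignment $A\mapsto(\Prim(A),\Ks_A,[1_A])$ classifies the unital separable nuclear
$\OOO_\infty$-absorbing C*-algebras whose ideals satisfy the UCT. Its range consists of all
triples $(X,F,\xi)$, where $X$ is a compact Dini space, $F$ is a countable cosheaf on $X$, and
$\xi\in\pi_0F(X)$.
\end{corollary}

\begin{proof}
The spectrum of a unital algebra is compact. Conversely, let $B\in\PPP$ realize $(X,F)$ with
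$X$ compact. Since $B$ is purely infinite, it contains a full properly infinite projection
\cite[\S2]{PR}. By \cite{Cuntz}, each $\xi\in K_0(B)$ is the class of such a projection $p$,
which is unique up to Murray--von Neumann equivalence. The corner $pBp$ realizes $(X,F,\xi)$.
If $A$ has the same invariant, then Theorem~\ref{main}(ii) gives an isomorphism
$A\ot\KKK\to B$ which sends $1_A\ot e_{11}$ to a full properly infinite projection of class
$\xi$. Hence $A\cong pBp$.
\end{proof}

The next corollary shows that nuclearity and the UCT put no restriction on the ideal lattice
or on the K-theory of the ideals.

\begin{corollary}
Let $B$ be any separable C*-algebra and let $X=\Prim(B)$. There are a tight algebra
$A\in\PPP$ over $X$ and an element of $E_X(A,B)$ which induces isomorphisms
$K_*(A(U))\cong K_*(B(U))$ for all open sets $U$. The algebra $A$ is unique up to isomorphism
over $X$.
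\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to $(X,\Ks_B)$, and use Theorem~\ref{equivalence}(i).
\end{proof}

We end with the bundles which show that the fiberwise criterion of \cite{Dad} fails in
infinite dimensions.

\begin{corollary}
Let $X$ be a second countable locally compact Hausdorff space. The continuous fields over $X$
which belong to $\PPP$ and have all fibers isomorphic to $\OOO_2\ot\KKK$ correspond
bijectively, up to isomorphism, to the equivalence classes of countable cosheaves $F$ such
that $F(X\setminus\{x\})\to F(X)$ is an equivalence for every $x\in X$.
\end{corollary}

\begin{proof}
The tight algebras over $X$ are the continuous fields with nonzero simple fibers. If such a
field $A$ is in $\PPP$, then its fiber $A(x)$ is a stable Kirchberg algebra satisfying the UCT.
The module $\Ks(A(x))$ is the cofiber of $\Ks_A(X\setminus\{x\})\to\Ks_A(X)$. It vanishes if
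and only if $A(x)\cong\OOO_2\ot\KKK$ \cite{Ror}. The result now follows from
Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BE} O.~Bratteli and G.~A. Elliott. Structure spaces of approximately
finite-dimensional C*-algebras, II. \emph{J. Funct. Anal.} 30 (1978).

\bibitem{Bunke} U.~Bunke. $E$-theory of $X$-C*-algebras and functor formalisms.
arXiv:2605.19863.

\bibitem{BEL} U.~Bunke, A.~Engel and M.~Land. A stable $\infty$-category for equivariant
$KK$-theory. arXiv:2102.13372.

\bibitem{Cuntz} J.~Cuntz. K-theory for certain C*-algebras. \emph{Ann. of Math.} 113 (1981).

\bibitem{Dad} M.~Dadarlat. Fiberwise $KK$-equivalence of continuous fields of C*-algebras.
\emph{J. K-Theory} 3 (2009).

\bibitem{DE} M.~Dadarlat and G.~A. Elliott. One-parameter continuous fields of Kirchberg
algebras. \emph{Comm. Math. Phys.} 274 (2007).

\bibitem{DM} M.~Dadarlat and R.~Meyer. E-theory for C*-algebras over topological spaces.
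\emph{J. Funct. Anal.} 263 (2012).

\bibitem{DP} M.~Dadarlat and C.~Pasnicu. Continuous fields of Kirchberg C*-algebras.
\emph{J. Funct. Anal.} 226 (2005).

\bibitem{Dix} J.~Dixmier. \emph{C*-algebras}. North-Holland, 1977.

\bibitem{FR} N.~J. Fowler and I.~Raeburn. The Toeplitz algebra of a Hilbert bimodule.
\emph{Indiana Univ. Math. J.} 48 (1999).

\bibitem{Gabe:O2} J.~Gabe. A new proof of Kirchberg's $\OOO_2$-stable classification.
\emph{J. Reine Angew. Math.} 761 (2020).

\bibitem{Gabe:lift} J.~Gabe. Lifting theorems for completely positive maps.
\emph{J. Noncommut. Geom.} 16 (2022).

\bibitem{Gabe:mem} J.~Gabe. Classification of $\OOO_\infty$-stable C*-algebras.
\emph{Mem. Amer. Math. Soc.} 293 (2024).

\bibitem{HK} H.~Harnisch and E.~Kirchberg. The inverse problem for primitive ideal spaces.
Preprint, SFB 478, M\"unster, 2005.

\bibitem{HL} K.~H. Hofmann and J.~D. Lawson. The spectral theory of distributive continuous
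lattices. \emph{Trans. Amer. Math. Soc.} 246 (1978).

\bibitem{Kat} T.~Katsura. On C*-algebras associated with C*-correspondences.
\emph{J. Funct. Anal.} 217 (2004).

\bibitem{Kir} E.~Kirchberg. Das nicht-kommutative Michael-Auswahlprinzip und die
Klassifikation nicht-einfacher Algebren. In \emph{C*-algebras (M\"unster, 1999)}. Springer,
2000.

\bibitem{Kir:Dini} E.~Kirchberg. The range of generalized Gelfand transforms on C*-algebras.
\emph{J. Operator Theory} 55 (2006).

\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam. Purely infinite C*-algebras: ideal-preserving zero
homotopies. \emph{Geom. Funct. Anal.} 15 (2005).

\bibitem{Kum} A.~Kumjian. On certain Cuntz--Pimsner algebras. \emph{Pacific J. Math.} 217
(2004).

\bibitem{LN} M.~Land and T.~Nikolaus. On the relation between K- and L-theory of C*-algebras.
\emph{Math. Ann.} 371 (2018).

\bibitem{MN:bootstrap} R.~Meyer and R.~Nest. C*-algebras over topological spaces: the
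bootstrap class. \emph{M\"unster J. Math.} 2 (2009).

\bibitem{MN:filtrated} R.~Meyer and R.~Nest. C*-algebras over topological spaces: filtrated
K-theory. \emph{Canad. J. Math.} 64 (2012).

\bibitem{PR} C.~Pasnicu and M.~R{\o}rdam. Purely infinite C*-algebras of real rank zero.
\emph{J. Reine Angew. Math.} 613 (2007).

\bibitem{Pim} M.~V. Pimsner. A class of C*-algebras generalizing both Cuntz--Krieger algebras
and crossed products by $\mathbb Z$. In \emph{Free probability theory}, Fields Inst. Commun.
12. Amer. Math. Soc., 1997.

\bibitem{Ror} M.~R{\o}rdam. \emph{Classification of nuclear, simple C*-algebras}.
Encyclopaedia Math. Sci. 126. Springer, 2002.

\bibitem{RS} J.~Rosenberg and C.~Schochet. The K\"unneth theorem and the universal coefficient
theorem for Kasparov's generalized K-functor. \emph{Duke Math. J.} 55 (1987).

\bibitem{Voi} D.~Voiculescu. A note on quasi-diagonal C*-algebras and homotopy.
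\emph{Duke Math. J.} 62 (1991).

\end{thebibliography}

\end{document}
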